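# The classical $Ra^{1/3}$ law is attained: steady Rayleigh–Bénard rolls at large Rayleigh number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth steady solutions of the Boussinesq equations with Nusselt number $Nu=(c+o(1))Ra^{1/3}$ as $Ra\to\infty$, and we identify the constant $c>0$. The result holds for every aspect ratio and every finite Prandtl number, with stress-free plates or Navier-slip plates of any fixed slip length. In the stress-free case it proves the asymptotic law derived formally by Chini and Cox. To our knowledge it is the first proof that the unforced Rayleigh–Bénard equations have solutions with $Nu\to\infty$.

## 1. Introduction

Consider, for $(x,z)\in(\mathbb R/2L\mathbb Z)\times(0,1)$,

$$Pr^{-1}(\partial_tu+u\cdot\nabla u)+\nabla p=\Delta u+Ra\,Te_z,\qquad \operatorname{div}u=0,\qquad \partial_tT+u\cdot\nabla T=\Delta T, \tag{1.1}$$

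$$T=\pm\tfrac12,\qquad u_2=0,\qquad \partial_zu_1=\pm\gamma u_1, \tag{1.2}$$

with the upper signs at $z=0$ and the lower signs at $z=1$. Here $\gamma\ge0$ is the inverse slip length, and $\gamma=0$ is the stress-free case. The Nusselt number $Nu$ is $1$ plus the space and long-time average of $u_2T$. The classical prediction, going back to Malkus [10], is $Nu\sim Ra^{1/3}$.

### Previous results

The rigorous theory consists mainly of upper bounds. For $\gamma=0$, Whitehead and Doering [17] proved $Nu\lesssim Ra^{5/12}$. Ding, Jin, Li and Wen [4] recently improved this to $Nu\lesssim Ra^{2/5}$, and noted that establishing optimality of the exponent $1/3$ would also require a rigorous lower bound. For $\gamma>0$, see [1, 5].

The conduction state has $Nu=1$ for every $Ra$, so the question about lower bounds is whether *some* solution transports much heat. The following was known.

- Bifurcation theory gives steady convective solutions, see for example [14], but no growth of $Nu$.
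- Chini and Cox [3], extending Robinson [15], predicted steady stress-free rolls with $Nu\sim c\,Ra^{1/3}$ by formal matched asymptotics. Computations by Wen et al. [16] agree with this prediction.
- Földes and Park [7] added noise of amplitude $\sigma$ to the infinite-Prandtl-number system and proved that the expected Nusselt number is at least $c(\sigma^3Ra)^{7/192}$ for large $Ra$. They report that no unconditional lower bound growing with $Ra$ was known for the standard equations.

### The result

A roll occupies the cell $D=(0,L)\times(0,1)$. Let $-\Delta\Psi_0=1$ in $D$, with $\Psi_0=0$ on $\partial D$. Parametrize $\partial D$ counterclockwise by the circulation $\tau=\int|\nabla\Psi_0|\,d\ell\in\mathbb R/L\mathbb Z$. Consider the $\tau$-periodic problem

$$\partial_\tau\Theta=\partial_y^2\Theta\quad(y>0),\qquad
\begin{cases}\Theta(\tau,0)=\frac12&\text{on the bottom side},\\ \Theta(\tau,0)=-\frac12&\text{on the top side},\\ \partial_y\Theta(\tau,0)=0&\text{on the vertical sides}.\end{cases} \tag{1.3}$$

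We require $\Theta$ to be a classical solution over each open side, to be continuous except at the four corner points on $y=0$, and to satisfy $|\Theta|\le Ce^{-cy}$. Proposition 4 shows that there is exactly one solution. Put

$$\kappa=-\frac1L\int_{\rm bottom}\partial_y\Theta(\tau,0)\,d\tau,\qquad E=\frac2L\int_0^L\big(\partial_z\Psi_0(x,0)\big)^2dx,\qquad a_*=\Big(\frac{\kappa}{1+\gamma E}\Big)^{2/3}.$$

The numbers $\kappa$ and $E$ are positive and depend only on $L$. We write $\xi=\min(x,L-x)$, $\eta=\min(z,1-z)$ and $\nabla^\perp=(\partial_z,-\partial_x)$.

**Theorem.** *Fix $L>0$, $0<Pr<\infty$ and $0\le\gamma<\infty$. For every sufficiently large $Ra$, the problem (1.1)–(1.2) has a smooth steady solution such that, as $Ra\to\infty$,*

$$Nu=\left(\frac{\kappa^{4/3}}{(1+\gamma E)^{1/3}}+o(1)\right)Ra^{1/3}.$$

*Moreover, $Ra^{-2/3}u\to a_*\nabla^\perp\Psi_0$ uniformly in $D$, the vorticity satisfies $Ra^{-2/3}\omega\to a_*$ locally uniformly in $D$, and $|T|\le C\exp(-c\,Ra^{1/3}\xi\eta)$ in $D$.*

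These solutions also solve the three-dimensional problem. Thus no bound $Nu=o(Ra^{1/3})$ can hold for slip plates, in two or three dimensions. Together with [4], the theorem places the growth exponent of the maximal two-dimensional stress-free heat transport in $[1/3,2/5]$.

The prefactor does not depend on $Pr$. For $\gamma=0$ and $L=1$, the numerical value reported in [3, 16] is $0.2723$. We do not treat no-slip plates or $Pr=\infty$, and we make no claim of stability.

### Method

One step of our proof resembles an idea of Gancedo, Granero-Belinchón and Salguero [8] for gravity Stokes flow. Gravity acts only through the horizontal derivative of the density, so a hydrostatic background can be subtracted. This cancellation turns a non-integrable kernel into an integrable one, and the supremum of the density then controls the geometry of the flow.

Here the difficulty is to exclude counter-rotating eddies at the corners of the roll. In units of the core vorticity, the strain at a corner is of order $\log Ra$. The boundary layer spans about $\log Ra$ dyadic scales, and each could contribute vorticity of order one. We subtract a different hydrostatic background at each scale, which makes the sum over scales converge (Lemmas 5 and 6).

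To do this we use quasiconformal streamline coordinates, a variant of Boussinesq's transformation for potential flow. In these coordinates the stagnation points disappear, and Nash–Moser theory applies with constants independent of $Ra$.

Problems like (1.3) go back to Childress [2]. For a passive scalar in a prescribed cellular flow they were justified in [13]. Constant-vorticity cores were constructed in a disk, by a different method, in [6].

## 2. The iteration

Set

$$\varepsilon=Ra^{-1/3},\qquad \Lambda=\log(1/\varepsilon),\qquad B=\sqrt{\log\Lambda},$$

$$r=\sqrt{\xi^2+\eta^2},\qquad \lambda=\lambda(r)=\max\Big\{1,\log\frac1{r+\varepsilon}\Big\}.$$

Thus $r$ is the distance to the nearest corner. Let $S=\{\xi\eta<\varepsilon\Lambda^2\}\subset D$. Its area is $O(\varepsilon\Lambda^3)$.

Let $\iota(x,z)=(L-x,1-z)$. Let $\mathcal K$ be the set of $g\in L^2(D)$ with $g\circ\iota=g$ and

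$$|g|\le\Lambda^{3/4}\ \text{ in }D,\qquad |g-1|\le\varepsilon\ \text{ in }D\setminus S,\qquad \int_S|g|\,\frac{\xi\eta}{r^4}\le\Lambda^{3/4}. \tag{2.1}$$

This set is closed and convex, and it contains $1_{D\setminus S}$.

Fix a compact interval $I\subset(0,\infty)$, to be chosen in Section 7. Given $(a,g)\in I\times\mathcal K$, define

$$A=a\varepsilon^{-2},\qquad -\Delta\Psi=g,\quad\Psi|_{\partial D}=0,\qquad \psi=A\Psi,\qquad u=\nabla^\perp\psi .$$

By odd reflection, $\Psi\in W^{2,p}$ for all $p<\infty$. Next solve the linear problems

$$u\cdot\nabla T=\Delta T,\qquad T=\pm\tfrac12\ \text{on the plates},\qquad \partial_xT=0\ \text{on the vertical sides}, \tag{2.2}$$

$$Pr^{-1}u\cdot\nabla h-\Delta h=\frac{Ra}A\,\partial_xT,\qquad h=\gamma\,\partial_n\Psi\ \text{on the plates},\qquad h=0\ \text{on the vertical sides}, \tag{2.3}$$

where $n$ is the outward normal.

We solve both in the $2L$-periodic strip, with $\Psi$ and $h$ odd in $x$ and $T$ even. The drift is bounded and divergence free. Hence Lax–Milgram and elliptic regularity give unique solutions $T\in W^{2,p}$ and $h\in W^{1,p}$. By uniqueness, $T\circ\iota=-T$ and $h\circ\iota=h$. The maximum principle gives $|T|\le\frac12$.

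If $h=g$, we have a steady solution of (1.1)–(1.2) with vorticity $\omega=Ag$.

*Convention.* Constants, including those in $\lesssim$ and $\asymp$, depend only on $L,Pr,\gamma,I$. All statements hold for sufficiently small $\varepsilon$. They are uniform in $(a,g)\in I\times\mathcal K$, as are all $o(1)$ terms.

## 3. Geometry of the flow

**Lemma 1.** *We have $\|\Psi-\Psi_0\|_{C^1}\le\varepsilon^{1/4}$. In a fixed neighbourhood of the corner $(0,0)$,*

$$\nabla\Psi=\mu(r)\big[(z,x)+O(r\lambda^{-1/4})\big],\qquad \mu\asymp\lambda, \tag{3.1}$$

*and likewise at the other corners. Throughout $D$, $\Psi\asymp\lambda\xi\eta$ and $|\nabla\Psi|\lesssim\lambda r$.*

*Proof.* By (2.1), $\|g-1\|_{L^3}\lesssim\varepsilon^{1/3}\Lambda^{7/4}$. The first claim follows from $W^{2,3}\subset C^1$.

Let $d=\min(L,1)/4$. We use a version of the corner expansion of Kiselev and Šverák [9]. If $f$ is bounded, $-\Delta\Phi=f$ and $\Phi|_{\partial D}=0$, then for $r\le d/4$,

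$$\nabla\Phi=\mu_f(r)\,(z,x)+O(r\|f\|_\infty),\qquad \mu_f(r)=\frac4\pi\int_{D\cap\{2r<|y|<d\}}\frac{y_1y_2}{|y|^4}f(y)\,dy. \tag{3.2}$$

To see this, extend $f$ and $\Phi$ oddly in both variables. In the disk $|y|<d$, the function $\Phi$ is the Newtonian potential of $f1_{|y|<d}$ plus a harmonic function. The latter is odd in both variables and $O(\|f\|_\infty)$, so its gradient is $O(r\|f\|_\infty)$. The region $|y|<2r$ also contributes $O(r\|f\|_\infty)$ to the gradient. For $|y|>2r$, expand the logarithmic kernel to second order. By parity only the $xz$ term survives, and it gives $\mu_f$. The gradient of the remainder is $O(r^2|y|^{-3})$, which integrates to $O(r)$.

If $r\ge\varepsilon^{1/4}$, apply (3.2) to $\Psi_0$ and use the $C^1$ bound. This gives $\nabla\Psi=\frac2\pi\log(1/r)\,(z,x)+O(r)$, and hence (3.1).

If $r<\varepsilon^{1/4}$, then $\lambda\asymp\Lambda$, and we apply (3.2) to $g$. The error is $O(r\Lambda^{3/4})$, and $S$ contributes $O(\Lambda^{3/4})$ to $\mu_g$. On $D\setminus S$ we have $g\asymp1$. This set lies in $\{|y|\ge\sqrt\varepsilon\}$ and contains the sector
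$$\{2\varepsilon^{1/4}<|y|<d,\ \tfrac12<y_2/y_1<2\}.$$
Hence $\mu_g\asymp\Lambda$, which proves (3.1).

For $r$ below a small fixed radius, the error term in the bracket in (3.1) is at most $r/10$. Integrating $\partial_z\Psi$ from $z=0$ when $z\le x$, and $\partial_x\Psi$ from $x=0$ when $x\le z$, gives $\Psi\asymp\lambda xz$. Away from the corners, use Hopf's lemma for $\Psi_0$ and the $C^1$ bound. ∎

**Lemma 2.** *There are $c_0>0$ and a smooth $\mathbb R/\mathbb Z$-valued function $\vartheta$ near $\partial D$ with the following properties. Put $\theta=A\vartheta$ and $Z=(\theta,\psi)$. Then $Z$ is a homeomorphism from $U=\{\Psi\le c_0\}\subset\overline D$ onto $(\mathbb R/A\mathbb Z)\times[0,c_0A]$, and*

$$J:=\det DZ=u\cdot\nabla\theta\asymp(A\lambda r)^2,\qquad |DZ|^2\lesssim J,\qquad \rho\asymp A\lambda r^2. \tag{3.3}$$

*Here $\rho$ is the distance from $Z$ to the nearest image of a corner. Each side of $D$ is mapped to an arc of length $\asymp A$. As $\varepsilon\to0$, $\vartheta$ converges uniformly, and the limit restricts to a homeomorphism $\partial D\to\mathbb R/\mathbb Z$.*

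*Proof.* Fix a smooth $\mathbb R/\mathbb Z$-valued function $\vartheta_0$ near $\partial D$ such that:

- it winds once along $\partial D$, with positive counterclockwise derivative except at the corners;
- it equals $\mathrm{const}\pm(\xi^2-\eta^2)$ near each corner;
- it depends only on $x$ near $(L/2,0)$.

Let $k_0$ be smooth and nondecreasing, with $k_0(t)=1$ for $t\le1$ and $k_0(t)=t$ for $t\ge2$. For a small fixed $r_0$, put $k(r)=k_0\big(\lambda(r)/\log(1/r_0)\big)$. Then $k=1$ for $r\ge r_0$ and $k\asymp\lambda$. Also $|k'|/k\le C/(r\lambda)$, with $C$ independent of $r_0$.

Define $\vartheta$ by replacing $\xi^2-\eta^2$ with $k(r)(\xi^2-\eta^2)$ near each corner. Near the origin,

$$\nabla\vartheta=2k\big[(x,-z)+O(r/\lambda)\big],\qquad \nabla^\perp\Psi=\mu\big[(x,-z)+O(r\lambda^{-1/4})\big].$$

If $r_0$ is small, this proves the first two estimates in (3.3) for $r\le r_0$. On $\partial D\cap\{r\ge r_0\}$ we have $\nabla^\perp\Psi_0\cdot\nabla\vartheta_0>0$. By Lemma 1, both estimates therefore hold on $\{\Psi\le2c_0\}$ if $c_0$ is small.

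The map
$$(\vartheta,\Psi):\{0<\Psi<2c_0\}\to(\mathbb R/\mathbb Z)\times(0,2c_0)$$
is a proper local diffeomorphism, hence a covering. For small $r_0$ and $c_0$, the level set $\{\vartheta=\vartheta_0(L/2,0)\}$ is a vertical segment on which $\Psi$ is strictly increasing. So the covering has one sheet. On $\partial D$, the function $\vartheta$ is strictly increasing and winds once. Thus $Z$ is a continuous bijection on the compact set $U$, and so a homeomorphism.

Near a corner with image $(\theta_c,0)$,
$$|\theta-\theta_c|+\psi\asymp A\lambda\big(|\xi^2-\eta^2|+\xi\eta\big)\asymp A\lambda r^2.$$
For $r\ge r_0$, both $\rho$ and $A\lambda r^2$ are $\asymp A$. The remaining claims follow from the formula for $\vartheta$, whose limit is obtained by setting $\varepsilon=0$. ∎

## 4. Parabolic estimates and the isothermal core

Use $\zeta=(\theta,\psi)$ as coordinates on $U$, and regard functions as periodic in $\theta\in\mathbb R$. Changing variables in the weak formulations turns (2.2) and (2.3) into

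$$\partial_\theta T=\operatorname{div}(\mathsf M\nabla T),\qquad Pr^{-1}\partial_\theta h-\operatorname{div}(\mathsf M\nabla h)=\operatorname{div}\big((T-T_0)\,b\big), \tag{4.1}$$

where

$$\mathsf M=\frac{DZ\,DZ^{T}}{J},\qquad b=\frac{Ra}{A}\,\frac{\partial_xZ}{J}.$$

**The constant $T_0$ in (4.1) is arbitrary**, because $\partial_xT=\partial_x(T-T_0)$. This is the hydrostatic cancellation.

The matrix $\mathsf M$ is symmetric and bounded, with determinant one. It is therefore uniformly elliptic, independently of $\varepsilon$. Dirichlet integrals in the two coordinate systems are comparable, and the Neumann condition becomes the conormal condition.

Let $\sigma\in\{1,1/Pr\}$, and suppose that $\sigma\partial_\theta f-\operatorname{div}(\mathsf M\nabla f)=\operatorname{div}F$. Given a base point $\zeta_0=(\theta_0,\psi_0)$, put

$$\hat f(Y,t)=f(\theta_0+Y_1+t,\ \psi_0+Y_2),$$

and define $\hat{\mathsf M}$ and $\hat F$ in the same way. Then

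$$\sigma\partial_t\hat f-\operatorname{div}_Y(\hat{\mathsf M}\nabla_Y\hat f)=\operatorname{div}_Y\hat F .$$

This is a uniformly parabolic equation with no drift. The cylinder $Q_R=(-R,R)^2\times(-R^2,0]$ corresponds to the box

$$P_R(\zeta_0)=(\theta_0-R-R^2,\ \theta_0+R)\times(\psi_0-R,\ \psi_0+R).$$

Write $\|\cdot\|_{Q}$ for the root mean square over $Q$. Each point of $P_R$ is visited during a set of times of measure at most $\min(2R,R^2)$. Hence

$$R^2\|\hat F\|_{Q_R}^2\lesssim\frac1{1+R}\int_{P_R}|F|^2. \tag{4.2}$$

We use two theorems of Nash and Moser [11, 12]. They hold for $F=0$ and measurable coefficients, with constants independent of $R$.

**(H1)** There is $\alpha\in(0,1)$ such that every solution in $Q_R$ satisfies
$$\operatorname{osc}_{Q_{R'}}\hat f\lesssim(R'/R)^\alpha\inf_{m\in\mathbb R}\|\hat f-m\|_{Q_R}\qquad(R'\le R/2).$$

**(H2)** Every nonnegative solution in $(-R,R)^2\times\mathbb R$ satisfies $\hat f(0,t_1)\lesssim\hat f(0,t_2)$ whenever $t_2-t_1\asymp R^2$.

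By (H1),

$$\operatorname{osc}_{P_{R'}}f\lesssim(R'/R)^\alpha\operatorname{osc}_{P_R}f\qquad(R'\le R). \tag{4.3}$$

This also holds for the upper halves of boxes based on the axis $\psi=0$, provided that $f$ is constant on the whole axis part of $P_R$, or satisfies the conormal condition there. Indeed, one reflects $f$ oddly about that constant, or evenly, and reflects $\mathsf M$ with its off-diagonal entries odd.

**Lemma 3.** *Let $0\le s_0\le c_0A/4$, and let $f\in C(\overline D)$ solve $\sigma u\cdot\nabla f=\Delta f$ in $\{\psi>s_0\}$. Then, for $s_0\le s\le\max\psi$,*

$$\operatorname{osc}_{\{\psi\ge s\}}f\lesssim e^{-c\varepsilon(s-s_0)}\operatorname{osc}_{\{\psi\ge s_0\}}f.$$

*In particular,*

$$|T|\lesssim e^{-c\varepsilon\psi}. \tag{4.4}$$

*Proof.* Let $R=1/\varepsilon$ and $s_0\le s\le c_0A/2$. Let $M,m$ be the maximum and minimum of $f$ on $\{\psi\ge s\}$, and let $M',m'$ be those on $\{\psi\ge s+R\}$. By the maximum principle, $M'$ and $m'$ are attained on the curve $\psi=s+R$.

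Take a base point on this curve. The line $Y=0$ runs around the curve with period $A\asymp R^2$. So (H2), applied to $M-f$, gives $M-m'\le C(M-M')$. Hence
$$M'-m'\le(1-1/C)(M-m).$$
Now iterate. The range $s>c_0A/2$ is covered by decreasing $c$, since $\psi\lesssim A$.

The sets $\{\psi\ge s\}$ are $\iota$-invariant and $T\circ\iota=-T$. So $\max|T|$ on such a set is half the oscillation, which gives (4.4). ∎

## 5. The heat flux

For the solution of (2.2), put $Nu=1+L^{-1}\int_Du_2T$.

**Proposition 4.** *Problem (1.3) has a unique solution, $\kappa>0$, and $Nu=(\kappa+o(1))\sqrt A$.*

*Proof. Uniqueness.* Let $V$ be the difference of two solutions. The function $\tau\mapsto\|V(\tau,\cdot)\|_{L^2}^2$ is continuous and periodic. Over each open side its derivative is $-2\|\partial_yV\|_{L^2}^2$. Thus $\partial_yV=0$, and so $V=0$.

*Compactness.* Take any sequence $\varepsilon\to0$ and any corresponding $(a,g)$. View $T$ as a function of $\vartheta$ and $y=\psi/\sqrt A$. Two points that differ by at most $s^2$ in $\vartheta$ and $s$ in $y$ lie in a common box $P_{2s\sqrt A}$. By (4.3) and its boundary version, these functions are locally equicontinuous on $y\ge0$, away from the four corner points.

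A subsequence therefore converges locally uniformly to some $\Theta$. By Lemma 2 we may regard $\Theta$ as a function of $(\tau,y)$. It takes the Dirichlet values in (1.3), and $|\Theta|\le\min(\frac12,Ce^{-cy})$ by (4.4).

*The limit equation.* In the layer along the bottom, test (2.2) with $\varphi=\phi(x)\chi(\psi/\sqrt A)$, where $\phi\in C_c^\infty(0,L)$ and $\chi\in C_c^\infty(0,\infty)$. Then $\int T(u\cdot\nabla\varphi+\Delta\varphi)=0$, and

$$u\cdot\nabla\varphi+\Delta\varphi=A\,\partial_z\Psi\,\phi'\chi+A|\nabla\Psi|^2\phi\chi''+O(\Lambda\sqrt A).$$

Substitute $dz=dy/(\sqrt A\,\partial_z\Psi)$, divide by $\sqrt A$, and use Lemma 1. In the limit,

$$\iint\Theta\,\big(\phi'\chi+\partial_z\Psi_0(x,0)\,\phi\chi''\big)\,dy\,dx=0.$$

This is the equation $\partial_\tau\Theta=\partial_y^2\Theta$. The other sides are treated in the same way.

On a vertical side we may use any even $\chi\in C_c^\infty(\mathbb R)$, because then $\partial_nT=\partial_n\varphi=0$ there. So the even extension of $\Theta$ solves the heat equation, which gives the Neumann condition. Thus $\Theta$ solves (1.3).

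*The flux.* The function $m(\tau)=\int_0^\infty\Theta\,dy$ is continuous, and $m'=-\partial_y\Theta(\tau,0)$ over each open side. It therefore takes constant values $m_{\rm left}$ and $m_{\rm right}$ on the vertical sides, and $m_{\rm right}-m_{\rm left}=L\kappa$. Since $\Theta\le\frac12$, Hopf's lemma gives $m'>0$ on the bottom. Hence $\kappa>0$.

By (2.2), the integral $\int_0^L(u_2T-\partial_zT)\,dx$ is independent of $z$, so it equals $L\,Nu$. Take $\phi\in C_c^\infty(0,1)$ with $\int\phi=1$. Then

$$L\,Nu=-\int_D\phi(z)\,T\,\partial_x\psi+O(1).$$

Outside fixed neighbourhoods of the vertical sides, the integrand is exponentially small by (4.4). Inside them, change variables from $x$ to $y$. Dominated convergence gives
$$L\,Nu/\sqrt A\to m_{\rm right}-m_{\rm left}=L\kappa.$$
The original sequence was arbitrary, so the convergence is uniform in $(a,g)$. ∎

## 6. The vorticity

Write $h=v+w$. Here $v$ solves (2.3) with zero boundary values, and $w$ solves the homogeneous equation with the boundary values of $h$.

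Extend $v$ and $b_1$ oddly across $\psi=0$, extend $T$ and $b_2$ evenly, and reflect $\mathsf M$ as before. Then $v$ satisfies the second equation of (4.1) in $|\psi|<c_0A$, for every constant $T_0$. Indeed, only the odd part of a test function contributes, and that part vanishes on the axis.

### Integral bounds

Let $W=1/(\lambda\rho)$, extended evenly. By (3.3) and $Ra/A\asymp\sqrt A$,

$$|b|^2\lesssim W,\qquad dx\,dz\asymp A^{-1}W\,d\zeta .$$

Since $(1+\rho)/A\gtrsim(r+\varepsilon)^2$, we have $\lambda\gtrsim\log\big(2+A/(1+\rho)\big)$. At fixed $\psi$, it follows that

$$\int_0^AW\,d\theta\lesssim\int_{|\psi|}^{CA}\frac{dt}{t\log\big(2+A/(1+t)\big)}\lesssim B^2+\log_+\frac1{|\psi|}.$$

Consequently,

$$\int_{[0,A]\times H}W\lesssim B^2|H|\quad\text{for intervals $H$ with }|H|\ge1,\qquad \int_{P_R}W\lesssim B^2R\quad\text{for }R\le1/\varepsilon. \tag{6.1}$$

For the second bound with $R\ge1$, note that $P_R$ covers boundedly many periods. For $R\le1$, use $W\le1/\rho$.

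By (4.4) and (6.1), $\|T\|_{L^2(D)}^2\lesssim B^2\varepsilon$. Testing the equation for $v$ with $v$ gives

$$\|\nabla v\|_{L^2(D)}^2\le(Ra/A)^2\|T\|_{L^2(D)}^2\lesssim B^2/\varepsilon .$$

Since $v=0$ on the axis, Cauchy–Schwarz in $\psi$ gives $\int_0^Av^2\,d\theta\lesssim|\psi|B^2/\varepsilon$. By (4.2), for every base point with $0<\psi_0\le c_0A/2$,

$$\|\hat v\|_{Q_{1/\varepsilon}}\lesssim B(1+\varepsilon\psi_0)^{1/2}. \tag{6.2}$$

### Summing over scales

For such a base point, define

$$e(R)^2=\frac1{1+R}\,\inf_{T_0\in\mathbb R}\int_{P_R(\zeta_0)}|T-T_0|^2\,|b|^2 .$$

**Lemma 5.** *There are $q\in(0,1)$ and $\alpha_1>0$ such that, with $R_j=q^j/\varepsilon$,*

$$|v(\zeta_0)|\lesssim\min(1,\varepsilon\psi_0)^{\alpha_1}\|\hat v\|_{Q_{R_0}}+\sum_{j\ge0}\min(1,\psi_0/R_j)^{\alpha_1}\,e(R_j).$$

*Proof.* We use a Campanato iteration. Let $v_j$ be the mean of $\hat v$ on $Q_{R_j}$, and let $X_j=\|\hat v-v_j\|_{Q_{R_j}}$.

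On $Q_{R_j}$ write $\hat v=v'+v''$, where $v''$ solves the inhomogeneous equation with zero values on the parabolic boundary. Choose the optimal $T_0$ for this scale. The energy estimate, Poincaré's inequality and (4.2) give $\|v''\|_{Q_{R_j}}\lesssim e(R_j)$. Applying (H1) to $v'$, we get

$$X_{j+1}\le Cq^\alpha X_j+Cq^{-2}e(R_j).$$

Fix $q\le\frac12$ with $Cq^\alpha\le\frac12$, and define $\alpha_1$ by $q^{\alpha_1}=\frac12$. We have $|v_{j+1}-v_j|\lesssim X_j$, and $v_j\to v(\zeta_0)$ by continuity. So for every $n\ge0$,

$$|v(\zeta_0)-v_n|+X_n\lesssim\sum_{j\ge n}X_j\lesssim2^{-n}X_0+\sum_{j\ge0}\min(1,2^{j-n})\,e(R_j).$$

If $2\psi_0>R_0$, take $n=0$ and use $|v_0|\le\|\hat v\|_{Q_{R_0}}$.

Otherwise, let $n$ be the last index with $R_n\ge2\psi_0$. The slab $|Y_2+\psi_0|<R_n/2$ fills half of $Q_{R_n}$, and $\hat v$ has mean zero on it by oddness. Hence $|v_n|\lesssim X_n$. Since $2^{j-n}\asymp(\psi_0/R_j)^{\alpha_1}$, the claim follows. ∎

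Fix $\beta=\min(\alpha,\alpha_1)/16$, and put $\delta(R)=R^{-\beta}+(\varepsilon R)^\beta$.

**Lemma 6.**

(a) *If $0<\psi\le c_0A/2$, then $|v|\lesssim B(1+\varepsilon\psi)^{1/2}\min(1,\psi)^\beta$.*

(b) *If $1\le\psi\le1/\varepsilon$ and $|\theta-\theta_c|\le\psi^{3/2}$ for some corner image $(\theta_c,0)$, then $|v|\lesssim B\,\delta(\psi)$.*

(c) *We have $|w|\lesssim1$ in $D$, and $|w|\lesssim(\varepsilon\rho)^\beta$ where $\rho\le1/\varepsilon$.*

*Proof.* (a) The box $P_{\psi_0}(\zeta_0)$ lies above the axis. So (4.3) and $|T|\le\frac12$ give

$$\operatorname{osc}_{P_R(\zeta_0)}T\lesssim\min(1,R/\psi_0)^\alpha. \tag{6.3}$$

Together with (6.1), this yields

$$e(R)\lesssim B\min(1,R)^{1/2}\min(1,R/\psi_0)^\alpha.$$

Also $\min(1,R)^{1/2}\le\min(1,\psi_0)^\beta\max(1,R/\psi_0)^\beta$. The terms of the sum in Lemma 5 therefore decay geometrically on both sides of $R_j\asymp\psi_0$. With (6.2), this proves (a).

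(b) Translate so that $\theta_c=0$. We first claim that, for $1\le R\le1/\varepsilon$,

$$\operatorname{osc}_{G_R}T\lesssim\delta(R),\qquad G_R:=[-3R^2,\,2R^{3/2}]\times[\tfrac12R^{7/8},\,2R]. \tag{6.4}$$

Let $R_*=\min(R^{3/2},c_1/\varepsilon)$, with $c_1$ small and fixed. If $3R>R_*$, then $\delta(R)\gtrsim1$ and there is nothing to prove.

Otherwise consider the box $P_{R_*}(-R^{3/2},0)$. It meets the axis within the interval $(-2\varepsilon^{-3/2}-c_1^2\varepsilon^{-2},\,0)$. For small $c_1$, this interval lies in the image of a single side of $D$. The boundary version of (4.3), with $R'=3R$, gives

$$\operatorname{osc}_{G_R\cap\{\theta\le-R^{3/2}\}}T\lesssim(R/R_*)^\alpha\lesssim\delta(R).$$

If $(\theta,\psi)\in G_R$ and $\theta>-R^{3/2}$, then the point $(-R^{3/2},\psi)$ lies in $P_{2R^{3/4}}(\theta,\psi)$. By (6.3), the values of $T$ at these two points differ by $O(R^{-\alpha/8})$. This proves (6.4).

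Now let $\zeta_0$ be as in (b), and let $\psi_0\le R\le1/\varepsilon$. The box $P_R(\zeta_0)$ is covered by $G_R$, its mirror image, and the strip $|\psi|<\frac12R^{7/8}$. Take for $T_0$ a value of $T$ on $G_R$. By (6.1) and (6.4),

$$e(R)^2\lesssim B^2\big(\delta(R)^2+R^{-1/8}\big)\lesssim B^2\delta(R)^2.$$

For $R\le\psi_0/2$, use $P_{\psi_0/2}(\zeta_0)\subset G_{\psi_0}$ and (4.3) to get

$$e(R)\lesssim B(R/\psi_0)^\alpha\,\delta(\psi_0).$$

The same bound holds for $\psi_0/2\le R\le\psi_0$, where $e(R)\lesssim e(\psi_0)$.

Finally, $\delta(R)\le(R/\psi_0)^\beta\delta(\psi_0)$ for $R\ge\psi_0$, and $\beta<\alpha_1$. So Lemma 5 and (6.2) give (b).

(c) The first bound is the maximum principle. For the second, let $\rho_0=\rho(\zeta_0)\le1/\varepsilon$ and $R=\sqrt{\rho_0/\varepsilon}$, so that $\rho_0\le R\le1/\varepsilon$. On the axis part of $P_R(\theta_0,0)$ we have $\rho/A\lesssim\varepsilon R$. There

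$$|w|\lesssim\lambda r\lesssim r^{1/2}\lesssim(\rho/A)^{1/4},\qquad\text{so}\qquad |w|\le m:=C(\varepsilon\rho_0)^{1/8}.$$

In the upper half of $Q_R$, compare $\pm\hat w-m$ with the homogeneous solution whose parabolic boundary values are $(\pm\hat w-m)_+$. That solution is $O(1)$ and vanishes on $Y_2=0$. Odd reflection and (H1) give

$$|w(\zeta_0)|\le m+C(\rho_0/R)^\alpha\lesssim(\varepsilon\rho_0)^\beta.\qquad∎$$

### Recovering the constraints

Let $\bar h$ be the value of $h$ at the centre of $D$.

**Proposition 7.** *We have*

$$|h|\le\Lambda^{2/3}\ \text{ in }D,\qquad |h-\bar h|\le\varepsilon^2\ \text{ in }D\setminus S,\qquad \int_S|h|\frac{\xi\eta}{r^4}\lesssim\Lambda^{2/3}\log\Lambda .$$

*Proof.* Let $s_1=\Lambda^{5/4}/\varepsilon$. By Lemma 6(a) and (c), $|h|\lesssim B\Lambda^{5/8}$ on $\{\psi\le s_1\}$.

Let $h'\in H^1_0(D)\cap C(\overline D)$ solve

$$Pr^{-1}u\cdot\nabla h'-\Delta h'=\partial_xF,\qquad F=(Ra/A)\,T\,1_{\{\psi>s_1\}}.$$

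Test with $(\pm h'-l)_+$ for $l\ge0$. The drift term vanishes, and

$$\int|\nabla(\pm h'-l)_+|^2\le\|F\|_\infty^2\,\big|\{\pm h'>l\}\big|.$$

Stampacchia's iteration gives $\|h'\|_\infty\le C(D)\|F\|_\infty$. By (4.4), this is at most $C\varepsilon^{-1}e^{-c\Lambda^{5/4}}\le\varepsilon^3$.

The function $h-h'$ solves the homogeneous equation in $\{\psi>s_1\}$. The maximum principle gives $|h|\lesssim B\Lambda^{5/8}$ in all of $D$, which proves the first claim. Lemma 3 gives

$$\operatorname{osc}_{\{\psi\ge2s_1\}}h\lesssim\Lambda e^{-c\Lambda^{5/4}}+\varepsilon^3.$$

By Lemma 1, $\psi\gtrsim\Lambda^2/\varepsilon$ on $D\setminus S$. This proves the second claim.

On $S$ we have $\psi\lesssim\Lambda^3/\varepsilon$. Use polar coordinates $(\rho,\phi)$ about the nearest corner image, so that $\psi=\rho\sin\phi$. By Lemma 1 and (3.3),

$$\frac{\xi\eta}{r^4}\,dx\,dz\asymp\frac{\psi}{\rho^3}\,d\zeta=\sin\phi\,d\phi\,\frac{d\rho}\rho .$$

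We split the integral into three ranges.

- For $\rho\le1$, Lemma 6(a) and (c) give $|h|\lesssim B\rho^\beta$. The contribution is $O(B)$.
- For $1\le\rho\le1/\varepsilon$, there are two cases. If $\psi\ge\rho^{2/3}$, then Lemma 6(b) applies. If not, then $\sin\phi\le\rho^{-1/3}$ and $|h|\lesssim B$. In both cases, using also Lemma 6(c),
$$|h|\sin\phi\lesssim B\big(\rho^{-2\beta/3}+(\varepsilon\rho)^\beta\big).$$
The contribution is $O(B)$.
- For $\rho\ge1/\varepsilon$, we have $\sin\phi\lesssim\min\big(1,\Lambda^3/(\varepsilon\rho)\big)$ and $|h|\le\Lambda^{2/3}$. The contribution is $O(\Lambda^{2/3}\log\Lambda)$. ∎

## 7. Proof of the theorem

**The core vorticity.** Test (2.3) with $\psi$. The drift term vanishes because $u\cdot\nabla\psi=0$. Integrating by parts and dividing by $A$ gives

$$\int_Dhg+\gamma\int_{\rm plates}(\partial_z\Psi)^2=\frac{Ra}{A^2}\int_Du_2T=\frac{Ra}{A^2}\,L\,(Nu-1).$$

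By (2.1), Proposition 7 and $|S|\lesssim\varepsilon\Lambda^3$, the first term is $L\bar h+o(1)$. By Lemma 1, the second is $\gamma LE+o(1)$. By Proposition 4, the right side is $L\kappa a^{-3/2}+o(1)$. Thus

$$\bar h=\mathcal H(a)+o(1),\qquad \mathcal H(a):=\kappa a^{-3/2}-\gamma E. \tag{7.1}$$

The function $\mathcal H$ is strictly decreasing, does not depend on $I$, and satisfies $\mathcal H(a_*)=1$. We now choose $I=[a_-,a_+]$, where $\mathcal H(a_-)=\frac54$ and $\mathcal H(a_+)=\frac34$. Then $\frac12\le\bar h\le\frac32$ for small $\varepsilon$.

**The fixed point.** Let $\Pi$ be the nearest-point projection of $\mathbb R$ onto $I$, and define

$$\mathcal F(a,g)=\big(\Pi(a+\bar h-1),\ h/\bar h\big).$$

By Proposition 7, $\mathcal F$ maps $I\times\mathcal K$ into itself for small $\varepsilon$.

Fix such an $\varepsilon$. The set $\mathcal K$ is bounded in $L^\infty$, so $L^2$ convergence in $\mathcal K$ implies $L^p$ convergence for every $p<\infty$. By linear elliptic theory, the map $(a,g)\mapsto h$ is continuous and bounded into $W^{1,p}(D)$. For $p>2$ this space embeds compactly in $C(\overline D)$. Hence $\mathcal F$ is continuous and has precompact image in $\mathbb R\times L^2(D)$. Schauder's theorem gives a fixed point $(a,g)$.

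If $\bar h>1$ at this fixed point, then $a=a_+$, which contradicts (7.1). If $\bar h<1$, then $a=a_-$, which also contradicts (7.1). Therefore $\bar h=1$ and $h=g$.

**The solution.** With $\omega=Ah$, we now have in the periodic strip

$$-\Delta\psi=\omega,\qquad Pr^{-1}u\cdot\nabla\omega=\Delta\omega+Ra\,\partial_xT,\qquad u\cdot\nabla T=\Delta T.$$

On the plates, $\psi=0$ and $\omega=\gamma\,\partial_n\psi$. These are the velocity conditions in (1.2). Elliptic bootstrapping shows that the solution is smooth up to the plates.

The field $\Delta u+Ra\,Te_z-Pr^{-1}u\cdot\nabla u$ is curl free. Its horizontal component is odd in $x$, so it has zero circulation around the period. It is therefore the gradient of a periodic pressure, and (1.1) holds.

Finally, (7.1) and $\bar h=1$ give $a\to a_*$ as $Ra\to\infty$. By Proposition 4,

$$Nu=(\kappa\sqrt{a_*}+o(1))\,Ra^{1/3}=\left(\frac{\kappa^{4/3}}{(1+\gamma E)^{1/3}}+o(1)\right)Ra^{1/3}.$$

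The statements about $u$, $\omega$ and $T$ follow from Lemma 1, (2.1) and (4.4). ∎
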